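\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Nm}{{\rm N}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\cl}[1]{{\mathcal #1}}
\newcommand{\fr}[1]{{\mathfrak #1}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Cubic Curves and Ranks of Twists]{Rational Points on Cubic Curves\\ and Ranks of Quadratic Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a smooth plane cubic curve over $\Q$ has $O(B^{1/2-1/800})$
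rational points of height at most $B$, with an absolute implied constant.
The proof combines sphere packing with a new estimate for $2$-Selmer
groups. The latter comes from showing that a large Selmer group forces
most small quadratic twists to have substantially smaller rank.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $C\subset\Proj^2$ be a smooth curve, given by a ternary cubic form $F$
with integer coefficients, and put
\[
N(B)=\#\{P\in C(\Q):\,H(P)\le B\},
\]
where $H(P)$ is the largest modulus of the coordinates of $P$ when these
are coprime integers. We seek bounds for $N(B)$ whose implied constants do
not depend on $F$. One expects that $N(B)\ll_\ep B^\ep$ for every $\ep>0$.
Heath-Brown~\cite{asterisque} showed how this would follow from a
hypothesis on the growth of ranks, and for elliptic curves with
non-trivial rational torsion there are unconditional results of this
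strength; see Bombieri and Zannier~\cite{BZ} and Dujella~\cite{Duj}.

Much less is known in general. The determinant method of
Heath-Brown~\cite{ann} gives $N(B)\ll_\ep B^{2/3+\ep}$, and
Walsh~\cite{Walsh} removed the $\ep$. Ellenberg and Venkatesh~\cite{EV}
were the first to reduce the exponent $2/3$. One of their tools was the
bound
\begin{equation}\label{hsave}
N(B)\ll_\ep B^\ep\bigl(1+B^{2/3}\|F\|^{-1/9}\bigr)
\end{equation}
for primitive $F$, in which $\|F\|$ is the largest modulus of a
coefficient. Heath-Brown and Testa~\cite{HBT} brought in the rank $r$ of
$\Jac(C)$, proving that
\begin{equation}\label{HBTbound}
N(B)\ll m^{r+2}\bigl(\log^2B+B^{2/(3m^2)}\log B\bigr)
\end{equation}
for every positive integer $m$. Tran~\cite{Tran} later replaced the right
hand side by $m^r(m^2+B^{2/(3m^2)})\log B$. From (\ref{hsave}),
(\ref{HBTbound}) and the estimate $2^r\ll_\ep\|F\|^{6+\ep}$, Heath-Brown
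and Testa deduced that $N(B)\ll B^{2/3-\delta}$ for any $\delta<1/110$.
Since then Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and
Zhao~\cite{six} have shown that an elliptic curve $E/\Q$ of rank $r$ and
discriminant $\Delta$ satisfies
\begin{equation}\label{sixbound}
2^r\le\#\Sel_2(E)\ll|\Delta|^{0.2785},
\end{equation}
and with this the same argument allows $\delta=1/63$.

Our aim is to bring the exponent below $1/2$. We do so by improving both
the dependence of $N(B)$ on the rank and the bound for the rank itself.
Write an elliptic curve $E/\Q$ as
\begin{equation}\label{model}
y^2=x^3+ax+b\qquad(a,b\in\Z),
\end{equation}
where no prime satisfies both $p^4\mid a$ and $p^6\mid b$, and set
$H_E=\max\{|a|^3,b^2\}$. If $E=\Jac(C)$ then $H_E\ll\|F\|^{12}$. For
$0\le s<1$ define
\[
\beta(s)=(1+\nu)\log(1+\nu)-\nu\log\nu,\qquad
\nu=\frac12\Bigl(\frac{1}{\sqrt{1-s^2}}-1\Bigr),
\]
with $\beta(0)=0$.

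\begin{theorem}\label{one}
Let $C$ be a smooth plane cubic curve over $\Q$, whose Jacobian $E$ has
rank $r$. Then for $0\le s<1$, $\ep>0$ and $B\ge1$ we have
\[
N(B)\ll_{s,\ep}B^\ep e^{\beta(s)r}
\Bigl(1+B^{2(1-s)/3}H_E^{-(1+8s)/108}\Bigr),
\]
uniformly in $C$.
\end{theorem}

For a comparison with (\ref{HBTbound}) take $s=1-m^{-2}$. When $m=2$ we
have $e^{\beta(s)}<1.89$. When $m\ge3$ the concavity of the logarithm
gives $e^{\beta(s)}\le e(\nu+\frac12)<0.99m$. This yields the following.

\begin{corollary}
For every integer $m\ge2$ we have
\[
N(B)\ll_{m,\ep}(0.99m)^rB^{2/(3m^2)+\ep}.
\]
\end{corollary}

Because of the factor $B^\ep$ this gives nothing new when $r$ is bounded.
It saves a power of $B$ when $r\gg\log B$, which is the case that governs
the uniform exponent.

If we insert (\ref{sixbound}) into Theorem~\ref{one} we reach the exponent
$0.529$. To pass $1/2$ we need the next result, which contains the main
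new idea of the paper. Put
\[
c=\frac{\beta(1/2)}{\log2}=0.40141\ldots,\qquad
\gamma=\frac{1}{6-4c}=0.22756\ldots.
\]

\begin{theorem}\label{two}
For every elliptic curve $E/\Q$, of rank $r$ say, and every $\ep>0$ we have
\[
2^r\le\#\Sel_2(E)\ll_\ep H_E^{\gamma+\ep}.
\]
\end{theorem}

This is sharper than (\ref{sixbound}) unless $|\Delta|$ is much smaller
than $H_E$.

We now combine the two theorems, using $2^r\ll H_E^{0.2276}$. If
$H_E\le B^{12}$ we take $s=0.2519$. Then $\beta(s)<0.08502$, so that
\[
\frac{0.2276\,\beta(s)}{\log2}<0.027918<\frac{1+8s}{108},
\]
and hence $N(B)\ll B^\ep(B^{0.34}+B^{0.49874})$. If
$B^{12}\le H_E\le B^{24}$ we take $s=1/5$. Then $\beta(s)<0.058$ and
$e^{\beta(s)r}\ll H_E^{0.02}$, whence
\[
N(B)\ll B^\ep\bigl(H_E^{0.02}+B^{8/15}H_E^{-0.004}\bigr)\ll B^{0.49+\ep}.
\]
If $H_E\ge B^{24}$ the choice $s=0$ gives $N(B)\ll B^{4/9+\ep}$. We have
therefore reached our goal.

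\begin{theorem}\label{three}
Every smooth plane cubic curve over $\Q$ satisfies
\[
N(B)\ll B^{1/2-1/800}
\]
for $B\ge1$, with an absolute implied constant.
\end{theorem}

The conjectured bound $B^\ep$ remains open, and our method will not reach
it. The proof of Theorem~\ref{two} sums over about $H_E^{1/6}$ quadratic
twists, and even $\gamma=1/6$ would only give an exponent near $0.44$.

The proofs owe much to earlier work. Theorem~\ref{one} follows Helfgott
and Venkatesh~\cite{HV}, who combined sphere packing with congruences to
an auxiliary prime. Our task there is to locate the points accurately in
the Mordell--Weil lattice, for an arbitrary plane model. For
Theorem~\ref{two} we turn Selmer classes into integer points on auxiliary
elliptic curves, as is done for ideal classes in~\cite{six}. In that
paper, and in the related work of Chan and Koymans~\cite{CK} on
$3$-torsion, every auxiliary curve is allowed the largest rank which
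descent permits. Our auxiliary curves are quadratic twists of $E$, and we
show that on average they have at most two thirds of this rank.

From now on implied constants may depend on $\ep$ and $s$, but on nothing
else. We write $\omega(n)$ for the number of prime factors of $n$, and
often use the bound $A^{\omega(n)}\ll|n|^\ep$ for constant $A$. We also use
the crude estimate $r\ll\log(2H_E)$, which is contained in
(\ref{sixbound}).

\section{The Packing Argument}

In this section we prove Theorem~\ref{one}. We may suppose that $F$ is
primitive, that $B$ is large, and that $N(B)\ge10$. Then
$\|F\|\ll B^{30}$, by~\cite[Theorem~4]{ann}. Let $\Pi$ be six times the
modulus of the discriminant of $F$. Each of $\log\Pi$, $\log H_E$ and $r$
is now $O(\log B)$.

We identify $C$ with $E$ by taking as origin a point $O$ counted by
$N(B)$. Let $T$ be the third intersection of $C$ with its tangent at $O$.
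Three distinct points $P,Q,R$ are then collinear exactly when $P+Q+R=T$.
We normalize the canonical height by
$\hat h(P)=\frac12\lim4^{-n}\log H(x(2^nP))$. The standard comparison of
heights, as in~\cite[\S2]{HBT}, reads
\[
\hat h(P)\ll1+\log H(P)+\log H(O)+\log\|F\|.
\]
Thus $T$ and all the points counted by $N(B)$ have canonical height
$O(\log B)$.

Take a global minimal model of $E$, with discriminant $\Delta$. For
$Z\in E(\Q)$ let $d(Z)^2$ be the denominator of $x(Z)$, with $d(O)=0$. For
each positive integer $q$ the condition $q\mid d(Z)$ defines a subgroup of
$E(\Q)$. Let $E_0$ be the subgroup of points whose reduction is
non-singular at every prime. Its index is at most
$\prod_{p\mid\Delta}\max\{4,\ord_p\Delta\}\ll B^\ep$. Finally write
$E(\C)=\C/(\Z+\tau\Z)$, with $\tau$ in the usual fundamental domain, and
let $|Z|$ be the distance from $Z$ to the origin in this flat torus.

\begin{lemma}\label{local}
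Put $h=\frac1{12}\log H_E$. For non-zero $Z\in E(\Q)$ we have
\[
\hat h(Z)=\log d(Z)+\log^+(1/|Z|)+\psi(Z),
\]
where $-h/2+O(1)\le\psi(Z)\le h+O(1)$. If $Z\in E_0$ and $|Z|\le1$ then
$\psi(Z)=h+O(1)$.
\end{lemma}

\begin{proof}
Write $\hat h$ as the sum of the N\'eron local heights. At a prime $p$ one
has
\[
-\tfrac1{24}\ord_p\Delta\le\frac{\lambda_p(Z)}{\log p}-\ord_pd(Z)
\le\tfrac1{12}\ord_p\Delta,
\]
with equality on the right if $Z$ has non-singular reduction;
see~\cite[Theorem~4.1]{Sil1} and~\cite[Theorem~VI.4.1]{Sil2}. At infinity
we represent $\pm Z$ by $z\in\C$ with $t=\im z/\im\tau\in[0,\frac12]$.
Then~\cite[Theorem~VI.3.4]{Sil2} gives
\[
\lambda_\infty(Z)=\pi\bigl(t^2-t+\tfrac16\bigr)\im\tau
-\log|1-e^{2\pi iz}|+O(1).
\]
Here $|1-e^{2\pi iz}|\asymp\min\{1,|Z|\}$, and
$-\frac1{12}\le t^2-t+\frac16\le\frac16$, and $t\,\im\tau\le|Z|$. The lemma
follows on summing, since
\[
\log|\Delta|+2\pi\,\im\tau=\log|\Delta|+\log^+|j(E)|+O(1)=12h+O(1).\qedhere
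\]
\end{proof}

For $Z\ne O$ let $q(Z)$ be the largest divisor of $d(Z)$ composed of primes
dividing $\Pi$, and put
\[
k(Z)=\lfloor\log^+(1/|Z|)\rfloor,\qquad w(Z)=q(Z)e^{k(Z)}.
\]
The remaining part of $d(Z)$ is controlled by a $3\times3$ determinant. In
the next lemma we extend $\hat h$ to $E(\Q)\otimes\R$.

\begin{lemma}\label{det}
Let $P,Q,R$ be non-collinear points counted by $N(B)$, and let
$Z_1,\ldots,Z_4$ be $Q-P$, $R-P$, $R-Q$ and $P+Q+R-T$. Then
\[
3\sum_{Z\in\{P,Q,R\}}\hat h(Z-T/3)
\le3\log B+4h+\sum_{i=1}^4\log w(Z_i)+O(1).
\]
\end{lemma}

\begin{proof}
Since $\hat h$ is a quadratic form, the left hand side equals
$\sum\hat h(Z_i)$. The determinant formed from primitive integer
coordinates of $P,Q,R$ is non-zero and has modulus at most $6B^3$. By
Lemma~\ref{local} it is therefore enough to show that this determinant is
divisible by $\prod d(Z_i)/q(Z_i)$.

Let $p\nmid\Pi$. The equation $F=0$ defines a smooth curve $\cl C$ over
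$\Z_p$, which together with the section $O$ is isomorphic to the minimal
model of $E$. Each $Z_i$ may be viewed as a morphism $\cl C^3\to\cl C$. The
inverse images of the zero section are four distinct prime divisors
$\cl D_i$ on the regular scheme $\cl C^3$, each isomorphic to $\cl C^2$. The
determinant is a non-zero section of $\cl O(1,1,1)$ which vanishes on the
generic fibre of each $\cl D_i$, so its divisor is at least $\sum\cl D_i$.
The $\Z_p$-point $(P,Q,R)$ meets $\cl D_i$ with multiplicity
$\ord_pd(Z_i)$, and the required divisibility follows.
\end{proof}

The numbers $w(Z_i)$ may be large, since our points can cluster at the bad
places. However such clustering also makes the points repel each other
more strongly. We pass to a subset on which the two effects can be
compared.

By Lemma~\ref{local} there is an absolute constant $A$ such that
$w(Z)\le B^A$ for every non-zero $Z$ of the form $P-Q$ or $P+Q+R-T$, with
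$P,Q,R$ counted by $N(B)$. A \emph{level} will be a pair of integers
$q\ge1$, $k\ge0$ such that $qe^k\le B^A$ and every prime factor of $q$
divides $\Pi$. For any fixed $\eta>0$ the number of possible $q$ is at most
\[
B^{A\eta}\prod_{p\mid\Pi}(1-p^{-\eta})^{-1}\ll_\eta B^{A\eta}\Pi^\eta,
\]
so there are $O(B^{\ep^2/2})$ levels. A \emph{cell} of level $(q,k)$ will be
a set of points counted by $N(B)$, any two of which satisfy
\[
P-Q\in E_0,\qquad q\mid d(P-Q),\qquad|P-Q|\le e^{-k}.
\]

Choose a level $(q,k)$, and a cell $\cl A$ of that level, so as to maximize
$(qe^k)^\ep\#\cl A$. Since $\im\tau\ll\log B$, the points counted by $N(B)$
can be divided into $O(B^\ep)$ cells of level $(1,0)$. Hence
\begin{equation}\label{NA}
N(B)\ll B^{(A+1)\ep}\#\cl A,
\end{equation}
and we may assume that $\#\cl A\ge10$. We put
\[
\mu=h+\log q+k,\qquad\rho=\tfrac49\mu+\bigl(\tfrac13+\ep\bigr)\log B.
\]

\begin{lemma}\label{ball}
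At least half of the points $P\in\cl A$ satisfy $\hat h(P-T/3)\le\rho$.
\end{lemma}

\begin{proof}
Let $Z$ be of the form $P$ or $T-P-Q$, with $P,Q\in\cl A$. Say that
$R\in\cl A$ is \emph{close} to $Z$ if $R=Z$ or $w(R-Z)>qe^kB^\ep$. Consider
the close points $R\ne Z$ for which $q(R-Z)$ and $k(R-Z)$ take given values
$q'$ and $k'$. Any two of them satisfy $q'\mid d(R-R')$ and $|R-R'|\le1$,
and if $k'\ge1$ they all lie within $e^{-k'}$ of $Z$. So they can be
divided into $O(1)$ cells of level $(q',k')$. By our choice of $\cl A$ each
such cell has at most $B^{-\ep^2}\#\cl A$ elements. On summing over the
levels we see that at most $1+O(B^{-\ep^2/2}\#\cl A)$ points are close
to $Z$.

Suppose that more than half of the points of $\cl A$ have
$\hat h(P-T/3)>\rho$. From among them we can pick a point $P$, then a point
$Q$ which is not close to $P$, and then a point $R$ which is close to none
of $P$, $Q$ and $T-P-Q$. These three points are not collinear, and
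Lemma~\ref{det} gives
\[
9\rho\le4\mu+(3+4\ep)\log B+O(1).
\]
This is false for large $B$.
\end{proof}

Since $\omega(\Pi)\ll\log B$ there is a prime $p\nmid\Pi$ with
\[
Y\le p\le2Y,\qquad Y=B^\ep\bigl(1+e^{2(1-s)\rho-\mu}\bigr).
\]
Divide the points provided by Lemma~\ref{ball} into $O(p)$ classes
according to their reduction modulo $p$. Distinct points of one class have
$pq\mid d(P-Q)$, so Lemma~\ref{local} shows that
\[
\hat h(P-Q)\ge\mu+\log p+O(1)\ge2(1-s)\rho.
\]
Regard $E(\Q)\otimes\R$ as Euclidean space with squared norm $\hat h$, and
send $P$ to
\[
\Bigl(P-T/3,\ \bigl(\rho-\hat h(P-T/3)\bigr)^{1/2}\Bigr)\in\R^{r+1}.
\]
This does not decrease distances. Each class therefore becomes a set of
vectors of length $\sqrt\rho$ whose mutual angles have cosine at most $s$.
By the theorem of Kabatiansky and Levenshtein~\cite{KL}, such a set in
$\R^n$ has at most $\exp\{(\beta(s)+o(1))n\}$ elements as $n\to\infty$.
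(For $s=0$ one has the elementary bound $2n$.) Thus
$\#\cl A\ll Ye^{(\beta(s)+\ep)r}$. Finally $\mu\ge h$, so that
\[
2(1-s)\rho-\mu\le\Bigl(\frac{2(1-s)}3+2\ep\Bigr)\log B-\frac{1+8s}9h.
\]
Since $r\ll\log B$, Theorem~\ref{one} now follows from (\ref{NA}) on
redefining $\ep$.

\section{Descent to Quadratic Twists}\label{descent}

We turn to Theorem~\ref{two}. Let $E$ be given by (\ref{model}), and put
\[
f(x)=x^3+ax+b,\qquad\Delta_0=2(4a^3+27b^2),\qquad X=H_E^{1/6}.
\]
We may assume that $X$ is large. If $f$ is reducible then $2$-descent and
Gauss's genus theory give $\#\Sel_2(E)\ll X^\ep$. So we suppose that
$K=\Q(\theta)$ is a cubic field, where $f(\theta)=0$.

As usual we identify $H^1(\Q,E[2])$ with the group of classes in
$K^*/K^{*2}$ whose norm is a square. For $p\le\infty$ put
$K_p=K\otimes\Q_p$, and call a class \emph{trivial at $p$} if it becomes a
square in $K_p$. Let $\cl S$ be the group of classes of square norm which
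have even order at every prime ideal, and which are trivial at infinity
and at each $p\mid\Delta_0$. Write $M=\#\cl S$. Selmer classes have even
order at the primes not dividing $\Delta_0$, and the groups
$K_p^*/K_p^{*2}$ have bounded size. Hence
\begin{equation}\label{SelM}
\#\Sel_2(E)\ll X^\ep M.
\end{equation}

The following lemma is a form of the reduction theory of binary quartics
used by Birch and Swinnerton-Dyer~\cite{BSD}. We give a direct proof.

\begin{lemma}\label{small}
There is an absolute constant $c_0\ge1$ such that every non-trivial
$\xi\in\cl S$ is represented by an element $u-v\theta$ with $u,v\in\Z$,
$|u|\le c_0X^2$ and $0<|v|\le c_0X$.
\end{lemma}

\begin{proof}
Let $\delta$ represent $\xi$. For $p\mid\Delta_0$ and for $p=\infty$ choose
$\eta_p\in K_p$ with $\delta\eta_p^2=1$. At the other primes $\Z_p[\theta]$
is the maximal order, and we choose $\eta_p$ so that $\delta\eta_p^2$ is a
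unit, with $\eta_p=1$ for almost all $p$. Let $I\subset K$ be the lattice
whose completions are $\eta_p\Z_p[\theta]$. Then
\begin{equation}\label{forms}
\delta\kappa^2=G_0(\kappa)+G_1(\kappa)\theta+G_2(\kappa)\theta^2,
\end{equation}
with quadratic forms $G_j$ which take integer values for $\kappa\in I$. For
$p\mid\Delta_0$ and for $p=\infty$ we have $G_2(\eta_p)=0$. At any other
prime the ternary form $G_2(\kappa)=\Tr(\delta\kappa^2/f'(\theta))$ is
unimodular on $I\otimes\Z_p$, and hence isotropic. So $G_2$ is isotropic
over $\Q$.

Introduce coordinates $\mathbf t\in\R^3$ on $K_\infty$ by writing
\[
\kappa=\eta_\infty X\bigl(t_0+t_1(\theta/X)+t_2(\theta/X)^2\bigr).
\]
The covolume of $I$ relative to $\Z[\theta]$ is
$|\Nm\delta|^{-1/2}=|\Nm\eta_\infty|$, so $I$ has covolume $1$ in these
coordinates. Since $\theta/X$ satisfies a monic cubic with bounded
coefficients, we have $G_j(\kappa)\ll X^{2-j}|\mathbf t|^2$.

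We claim that $G_2$ has a non-trivial zero in $I$ with $|\mathbf t|\ll1$. If
the shortest non-zero vector of $I$ is shorter than a suitable absolute
constant then $|G_2|<1$ there, and this vector will do. Otherwise $I$ has a
basis of vectors of bounded length. In such a basis $G_2$ is one of
finitely many isotropic integral forms, and the claim again holds.

At this zero, (\ref{forms}) becomes $\delta\kappa^2=u-v\theta$ with
$u\ll X^2$ and $v\ll X$. If $v$ were zero the norm $u^3$ would be a square.
Then $u$ would be a square, and $\xi$ would be trivial.
\end{proof}

Let $\cl V$ be the set of non-zero integers $v$ with $|v|\le c_0X$, and let
$r_v$ be the rank of the quadratic twist
\[
E_v:\quad y^2=\Nm(x-v\theta)=x^3+av^2x+bv^3.
\]
By Lemma~\ref{small} each non-trivial element of $\cl S$ comes from an
integer point on $E_v$ for some $v\in\cl V$. We now use the bound of
Helfgott and Venkatesh~\cite[Corollary~3.11]{HV}, in the form given
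in~\cite[Theorem~5.1]{six}. It states that an integral Weierstrass equation
of discriminant $D$ and rank $n$ has $O(|D|^\ep e^{(\beta(1/2)+\ep)n})$
integer solutions. As $r_v\ll\log X$, we obtain
\begin{equation}\label{Msum}
M\ll X^\ep\sum_{v\in\cl V}2^{cr_v}.
\end{equation}

A $2$-descent on $E_v$ shows only that $2^{r_v}\ll X^\ep M$, and this leads
back to the exponent in (\ref{sixbound}). In the next section we shall
prove the following stronger bound on average.

\begin{prop}\label{average}
We have
\[
\sum_{v\in\cl V}2^{r_v}\ll X^{1+\ep}M^{2/3}.
\]
\end{prop}

Given this, H\"older's inequality and (\ref{Msum}) yield
$M\ll X^{1+2\ep}M^{2c/3}$. Thus $M\ll H_E^{(1+2\ep)\gamma}$, and
Theorem~\ref{two} follows from (\ref{SelM}).

\section{Ranks of Twists}

To prove Proposition~\ref{average} we fix a class $\xi\in\cl S$ and ask for
how many $v$ it can come from a rational point of $E_v$. We shall see that
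each such $v$ is, up to sign, the norm of an ideal lying in a subgroup of
index about $M$ in the class group of a quartic field. This is related to
Smith's use of governing fields for $4$-Selmer groups~\cite{Smith}, but we
need to work with $v$ far smaller than the discriminant. We therefore
multiply three such ideals together, in the manner of Linnik, and count the
products by means of the next lemma. Its proof is postponed
to~\S\ref{genusproof}.

\begin{lemma}\label{genus}
Let $0<\ep<\frac12$, let $X$ be sufficiently large in terms of $\ep$, and
put $U=X^\ep$. Let $L$ be a quartic field with discriminant
$|D_L|\le31X^6$, having at least $U/(16\log U)$ unramified prime ideals of
degree one with norms in $(U,2U]$. Let $\Gamma$ be a subgroup of $\Cl(L)$
which contains all squares. Then for $Y\ge X^3$ the number of integral
ideals of norm at most $Y$ whose class lies in $\Gamma$ is
\[
\ll\frac{X^{12\ep}\,Y}{[\Cl(L):\Gamma]}.
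\]
\end{lemma}

The map $(x,y)\mapsto x-v\theta$ embeds $E_v(\Q)/2E_v(\Q)$ in $K^*/K^{*2}$.
The classes in its image have square norm, and have even order at all
primes not dividing $v\Delta_0$. Let $W_v$ be the subgroup of the image
consisting of the classes which are trivial at infinity and at every
$p\mid v\Delta_0$. Then
\begin{equation}\label{Wv}
W_v\subseteq\cl S\qquad\mbox{and}\qquad2^{r_v}\ll X^\ep\#W_v.
\end{equation}

We first arrange a supply of small primes. Let $\cl P$ be the set of primes
in $(U,2U]$ which do not divide $\Delta_0$, so that
$\#\cl P\ge U/(2\log U)$. Call $\xi\in\cl S$ \emph{good} if it is trivial at
one eighth or more of the primes in $\cl P$. For $p\in\cl P$ the image of
$\cl S$ in $K_p^*/K_p^{*2}$ consists of classes of units with square norm,
of which there are at most four. So at least a quarter of the elements of
the group $W_v$ are trivial at $p$. Averaging over $p$, we find that the
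proportion $\phi$ of good elements in $W_v$ satisfies
$\phi+(1-\phi)/8\ge1/4$, whence $\phi\ge1/7$. It follows that
\begin{equation}\label{good}
\sum_{v\in\cl V}\#W_v\ll X+\sum_{\xi\ne1\ {\rm good}}n(\xi),\qquad
n(\xi)=\#\{v\in\cl V:\,\xi\in W_v\}.
\end{equation}

Fix a good class $\xi\ne1$, and a representative $\delta=u_0-v_0\theta$ as
in Lemma~\ref{small}. Let $\zeta_1,\zeta_2,\zeta_3$ be square roots of the
conjugates $\delta_1,\delta_2,\delta_3$ of $\delta$. Their product is a
non-zero integer $y_0$. Define
\[
g(x,z)=\prod\bigl(x-(\pm\zeta_1\pm\zeta_2\pm\zeta_3)z\bigr),
\]
the product being over the four choices with an even number of minus signs.
The Galois group acts on the $\zeta_i$ by permutations combined with an
even number of sign changes. So $g$ has integer coefficients, and these are
bounded by a power of $X$. Its roots are distinct, since their differences
are $\pm2(\zeta_i\pm\zeta_j)$.

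If a root were rational then, after an even change of signs, the Galois
group would simply permute the $\zeta_i$, and $\delta$ would be a square in
$K$. Nor can $g$ be a product of two rational quadratics, because its
splitting field contains the cubic irrationality $\delta_1$. Hence a root
$\vartheta$ of $g(x,1)$ generates a quartic field $L$.

Suppose that $\xi$ is trivial at a prime $p$. Then $\delta=\eta^2$ with
$\eta\in K_p$, and we may choose the sign of $\eta$ so that $\Nm\eta=y_0$.
The roots of $g(x,1)$ are now $\Tr(\eta)$ and the three conjugates of
$2\eta-\Tr(\eta)$, so that
\begin{equation}\label{split}
L\otimes\Q_p\cong\Q_p\times K_p.
\end{equation}
This applies to every $p\mid\Delta_0$, while the other primes are
unramified in both $K$ and $L$. Thus $|D_L|=|D_K|\le31X^6$. Since $\xi$ is
good, (\ref{split}) also provides the prime ideals required in
Lemma~\ref{genus}.

The next lemma is essentially due to Tsimerman~\cite[Lemma~6.1]{Ts}.

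\begin{lemma}\label{tworank}
We have $[\Cl(L):\Cl(L)^2]\gg X^{-\ep}M$.
\end{lemma}

\begin{proof}
Let $\cl G$ be the Galois group of the largest extension of $\Q$ unramified
outside $\Delta_0$ and infinity, so that
$\cl S\subseteq H^1(\cl G,E[2])$. Let $\cl M$ be the permutation module over
$\F_2$ on the roots of $g$, and let $\cl M_0$ be the submodule of vectors
with sum zero. The three ways of pairing off the roots are permuted in the
same way as the $\delta_i$. Hence there are exact sequences
\[
0\to\F_2\to\cl M_0\to E[2]\to0,\qquad0\to\cl M_0\to\cl M\to\F_2\to0,
\]
and these show that $M\le2\,\#H^1(\cl G,\cl M)\,\#H^2(\cl G,\F_2)$. By
Tate's global Euler characteristic formula we have
$\#H^2(\cl G,\F_2)=2^{\omega(\Delta_0)}$. By Shapiro's lemma
$H^1(\cl G,\cl M)$ is the group of quadratic characters of $L$ unramified
outside $\Delta_0$ and infinity. Kummer theory bounds its order by
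$2^{4+4\omega(\Delta_0)}[\Cl(L):\Cl(L)^2]$, and the lemma follows.
\end{proof}

Let $J$ be the product of $v_0$ and the discriminant of $g$. Let
$\Gamma\subseteq\Cl(L)$ be generated by the squares and by the prime ideals
dividing $J$. Since $J$ is bounded by a power of $X$, Lemma~\ref{tworank}
gives
\begin{equation}\label{index}
[\Cl(L):\Gamma]\gg X^{-2\ep}M.
\end{equation}

\begin{lemma}\label{ideal}
If $\xi\in W_v$ then $L$ has an integral ideal of norm $|v|$ whose class
lies in $\Gamma$.
\end{lemma}

\begin{proof}
Put
\[
\kappa(x,z)=x^2+2y_0\delta^{-1}xz+(\Tr(\delta)-2\delta)z^2,
\]
and let $\kappa_1,\kappa_2,\kappa_3$ be its conjugates. Direct expansion
gives
\[
\zeta_1\kappa_1\pm\zeta_2\kappa_2=(\zeta_1\pm\zeta_2)
\bigl((x\pm\zeta_3z)^2-(\zeta_1\mp\zeta_2)^2z^2\bigr).
\]
On multiplying these two identities we get
$\delta_1\kappa_1^2-\delta_2\kappa_2^2=(\delta_1-\delta_2)g(x,z)$, and
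likewise for the other pairs of indices. So for rational $x,z$ we have
\begin{equation}\label{param}
\delta\kappa(x,z)^2+v_0g(x,z)\theta\in\Q.
\end{equation}
The three coefficients of $\kappa(x,z)$ form a basis of $K$. Thus
$\kappa(x,z)$ parametrizes a smooth conic in the projective plane attached
to $K$. By (\ref{param}) this is the conic $G_2=0$, where $G_2$ is defined
by (\ref{forms}) for our present $\delta$.

If $\xi\in W_v$ then $x_1-v\theta=\delta\kappa^2$ for some $x_1\in\Q$ and
$\kappa\in K^*$. Here $G_2(\kappa)=0$, so $\kappa=\lambda\kappa(x,z)$ with
$\lambda\in\Q^*$ and coprime integers $x,z$. Comparing coefficients of
$\theta$ we obtain
\[
v=\lambda^2v_0g(x,z).
\]

Suppose that $p\nmid J$ and $p\mid g(x,z)$. Then $p\nmid z$, and the only
prime of $L$ above $p$ which divides $x-\vartheta z$ is
$(p,x-\vartheta z)$. It has norm $p$, and it occurs in $x-\vartheta z$ with
exponent $\ord_pg(x,z)$. Moreover $\ord_pg(x,z)\equiv\ord_pv\pmod2$ for
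every $p\nmid J$.

For each $p\mid v$ we now choose a prime ideal $\fr p$ of norm $p$. If
$p\nmid J$ and $\ord_pv$ is odd we take the one just described. Otherwise
any choice will do, and one exists by (\ref{split}), since $\xi$ is trivial
at $p$. The ideal $\fr v=\prod_{p\mid v}\fr p^{\ord_pv}$ has norm $|v|$, and
$(x-\vartheta z)\fr v$ has even order at every prime not dividing $J$. So
the class of $\fr v$ lies in $\Gamma$.
\end{proof}

Lemma~\ref{ideal} provides at least $n(\xi)/2$ distinct ideals of norm at
most $c_0X$ with classes in $\Gamma$. The product of any three has its class
in $\Gamma$ and has norm at most $Y=(c_0X)^3$. By the divisor bound each
product arises $O(X^\ep)$ times. Lemma~\ref{genus} and (\ref{index})
therefore give
\[
n(\xi)^3\ll X^{3+15\ep}M^{-1}.
\]
There are fewer than $M$ classes $\xi$ in (\ref{good}), and so by
(\ref{Wv}) we have
\[
\sum_{v\in\cl V}2^{r_v}\ll X^{1+6\ep}M^{2/3}.
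\]
This proves Proposition~\ref{average}.

\section{Proof of Lemma~\ref{genus}}\label{genusproof}

Counting ideals in a given class amounts to counting points in lattices of
rank four. The difficulty is that $Y$ may be as small as $|D_L|^{1/2}$, so
that a skew lattice can contain far more points than its volume predicts.
We shall show that skew lattices are rare, using the invariance of $\Gamma$
under multiplication by squares of small primes. The use of such primes to
control class group torsion goes back to Ellenberg and
Venkatesh~\cite{EV2}. The system of inequalities below is modelled on that
of Eskin, Margulis and Mozes~\cite{EMM}.

Write $D=|D_L|$, and give $L\otimes\R$ the Euclidean norm whose square is
the sum of $|\iota(x)|^2$ over the four embeddings $\iota$ of $L$ in $\C$.
Let $\cl T$ be the group of elements of $L\otimes\R$ of norm $1$ whose
components are all real and positive. We fix a Haar measure on $\cl T$
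depending only on the signature of $L$. The componentwise moduli of the
units form a lattice $\cl U\subset\cl T$, whose covolume has the same order
as the regulator $R_L$. For a fractional ideal $\fr a$ and $t\in\cl T$ put
\[
\Lambda(\fr a,t)=(D^{1/2}\,\Nm\fr a)^{-1/4}\,t\,\fr a.
\]
This lattice has covolume $1$. If a non-zero $x\in\fr a$ gives a vector of
length $\ell$, then the integral ideal $x\fr a^{-1}$ satisfies
\begin{equation}\label{norm}
1\le\Nm(x\fr a^{-1})\le D^{1/2}\ell^4.
\end{equation}
Let $\lambda_1\le\cdots\le\lambda_4$ be the successive minima, and put
$\alpha_0=1$ and $\alpha_i=(\lambda_1\cdots\lambda_i)^{-1}$. Minkowski's
theorems give $\lambda_1\ll1$ and $\alpha_4\asymp1$, while (\ref{norm})
gives $\alpha_i\ll X^3$.

Set $\sigma=1-\ep$. The mean of $\alpha_i(\Lambda(\fr a,t))^\sigma$ over
$t\in\cl T/\cl U$ depends only on the class of $\fr a$. We average it further
over the classes in a coset of $\Gamma$, and let $I_i$ be the largest value
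obtained as the coset varies. Thus $I_0=1$ and $I_4\ll1$. The dual of
$\Lambda(\fr a,t)$ is isometric to
$\Lambda(\fr a^{-1}\fr d^{-1},t^{-1})$, where $\fr d$ is the different. By
Mahler's transference theorem we have
$\alpha_3(\Lambda)\asymp\lambda_4(\Lambda)\asymp\alpha_1(\Lambda^*)$, and
hence
\begin{equation}\label{dual}
I_3\ll I_1.
\end{equation}

\begin{lemma}\label{contract}
Let $\cl Q$ be the set of prime ideals in the hypothesis of
Lemma~\ref{genus}. For $i=1,2$ and $\Lambda=\Lambda(\fr a,t)$ we have
\[
\frac1{\#\cl Q}\sum_{\fr p\in\cl Q}\alpha_i\bigl(\Lambda(\fr p^2\fr a,t)\bigr)^\sigma
\le\frac12\alpha_i(\Lambda)^\sigma
+4U^2\bigl(\alpha_{i-1}(\Lambda)\alpha_{i+1}(\Lambda)\bigr)^{\sigma/2}.
\]
\end{lemma}

\begin{proof}
Let $\fr p\in\cl Q$ have norm $p$. Then
$\Lambda(\fr p^2\fr a,t)=p^{-1/2}\Lambda_{\fr p}$, where
$p^2\Lambda\subseteq\Lambda_{\fr p}\subseteq\Lambda$. Since $i\le2$ we have
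\begin{equation}\label{triv}
\alpha_i\bigl(\Lambda(\fr p^2\fr a,t)\bigr)\le p\,\alpha_i(\Lambda_{\fr p})
\le2U\alpha_i(\Lambda).
\end{equation}
Note that $\alpha_i^2=\alpha_{i-1}\alpha_{i+1}\lambda_{i+1}/\lambda_i$. So
if the minima of $\Lambda$ satisfy $\lambda_{i+1}\le4U^2\lambda_i$, the
lemma follows at once from (\ref{triv}).

Suppose instead that $\lambda_{i+1}>4U^2\lambda_i$. Let $V$ be the real span
of independent vectors attaining $\lambda_1,\ldots,\lambda_i$. Every vector
of $\Lambda$ shorter than $\lambda_{i+1}$ lies in $V$, and the $i$-th
minimum of $\Lambda_{\fr p}$ is at most $p^2\lambda_i<\lambda_{i+1}$. Hence
the first $i$ minima of $\Lambda$ and of $\Lambda_{\fr p}$ are those of
their intersections with $V$. Minkowski's second theorem, applied in $V$,
now gives
\[
\alpha_i(\Lambda_{\fr p})\ll
\frac{\alpha_i(\Lambda)}{[\Lambda\cap V:\Lambda_{\fr p}\cap V]}.
\]

Let $x\in\fr a$ correspond to a shortest non-zero vector of $\Lambda$. If
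$\fr p\nmid x\fr a^{-1}$ then, since $\fr p$ is unramified, $x$ has order
$p^2$ in $\fr a/\fr p^2\fr a$. The index above is then at least $p^2$, so
that $\alpha_i(\Lambda(\fr p^2\fr a,t))\ll U^{-1}\alpha_i(\Lambda)$. By
(\ref{norm}) the ideal $x\fr a^{-1}$ has norm $O(X^3)$. It is therefore
divisible by only $O(1)$ primes of $\cl Q$, and for these we use
(\ref{triv}). The average in the lemma is thus
\[
\ll\bigl(U^{-\sigma}+U^{\sigma-1}\log U\bigr)\alpha_i(\Lambda)^\sigma.
\]
Since $0<\sigma<1$, it is at most $\frac12\alpha_i(\Lambda)^\sigma$ once $X$
is large enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{genus}]
Multiplication by $\fr p^2$ permutes the classes in each coset of $\Gamma$.
So on averaging Lemma~\ref{contract} and using Cauchy's inequality we obtain
\[
I_1\le8U^2I_2^{1/2},\qquad I_2\le8U^2(I_1I_3)^{1/2}.
\]
By (\ref{dual}) the second of these gives $I_2\ll U^2I_1$, and the first then
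gives $I_1\ll U^6$. Thus $I_i\ll U^8$ for every $i$. As
$\alpha_i\ll X^{3\ep}\alpha_i^\sigma$, the mean of $\max_i\alpha_i$ over
$t\in\cl T/\cl U$ and over the classes in $\Gamma$ is $O(X^{11\ep})$.

Put $\ell=4(Y/D^{1/2})^{1/4}$, so that $\ell\ge1$. Let $\nu(\fr a,t)$ be the
number of vectors in $\Lambda(\fr a,t)$ of length at most $\ell$. Then
\[
\nu(\fr a,t)\ll\prod_{j=1}^4(1+\ell/\lambda_j)\ll\ell^4\max_i\alpha_i.
\]
An integral ideal of norm at most $Y$ in the class of $\fr a^{-1}$ has the
form $x\fr a^{-1}$, with $x\in\fr a$ determined up to units. If $t$ is chosen
so that all the components of $tx$ have the same modulus, then $x$ gives a
vector of length at most $\ell/2$. So the set of $t\in\cl T$ for which this
length is at most $\ell$ has measure $\gg1$. Summing over the unit
multiples of $x$, we see that the number of such ideals is
\[
\ll\int_{\cl T/\cl U}\nu(\fr a,t)\,dt.
\]
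We now sum over the classes in $\Gamma$, and obtain a total
\[
\ll\#\Gamma\cdot R_L\,YD^{-1/2}X^{11\ep}.
\]
The lemma follows from Landau's bound $\#\Cl(L)R_L\ll D^{1/2}(\log D)^3$.
\end{proof}

\end{document}
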